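\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\uu}{\mathbf u}
\newcommand{\WW}{\mathbf W}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\dt}{\partial_t}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\muN}{\mu^{\otimes N}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
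\numberwithin{equation}{section}

\title[Mean-field limit of the Schr\"odinger linear sigma model]{On the mean-field limit of the Schr\"odinger\\ linear sigma model on the two-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger linear sigma model, a system of $N$ Wick-ordered defocusing cubic nonlinear Schr\"odinger equations (NLS) on $\T^2$, with random data as rough as the Gaussian free field. We prove that it converges to the mean-field NLS as $N\to\infty$, on every finite time interval. This holds for all chaotic initial laws with relative entropy $O(N)$ with respect to the free field, and the limit equation is globally well-posed in the class of finite entropy. For a class of Gaussian data away from equilibrium, we show that the entropy of the whole system relative to the product of the mean-field laws stays bounded in $N$. This gives propagation of chaos in total variation and the optimal rate $N^{-1/2}$ for empirical averages. The proofs use neither smoothing nor dispersion.
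\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Schr\"odinger linear sigma model and its mean-field limit}

This paper concerns the following system of $N$ cubic nonlinear Schr\"odinger equations (NLS) on $\T^2=(\R/2\pi\Z)^2$:
\begin{equation}\label{sys0}
i\dt u_j=(1-\Delta)u_j+\frac1N\sum_{k=1}^N|u_k|^2u_j,\qquad j=1,\dots,N.
\end{equation}
We call it the Schr\"odinger linear sigma model ($\mathrm{SLSM}_N$). Its initial data will be random and as rough as a sample of its Gibbs measure, so the $u_j$ are distributions and the nonlinearity must be renormalized. Our aim is to prove that, as $N\to\infty$, the components become independent and each of them follows the mean-field NLS
\begin{equation}\label{mf0}
i\dt u=(1-\Delta)u+\E[|u|^2]\,u .
\end{equation}

We first review earlier work. The Gibbs measure of \eqref{sys0} is the complex version of Wilson's $O(N)$ linear sigma model \cite{Wil}. The large $N$ limit of this measure was studied by Shen-Smith-Zhu-Zhu \cite{SSZZ} and, without perturbative assumptions, by Delgadino-Smith \cite{DS}. Three dynamics are naturally attached to it: heat, wave and Schr\"odinger. For the stochastic heat equation, the mean-field limit was proved in \cite{SSZZ}. For the stochastic damped wave equation it was proved by Liu-Liu-Oh \cite{LLO}, with the rate $N^{-1/2}$ for short times, and for all times at Gibbs equilibrium. Czernik-Liu-Liu \cite{CLL} connected the two results through the small-mass limit. These dynamical results all subtract the linear solution, use the smoothing of the Duhamel integral to solve for the remainder, and control the remainder globally by an energy estimate.

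The Schr\"odinger equation has no such smoothing. Already for $N=1$, the construction of solutions by Bourgain \cite{Bou} requires delicate counting estimates, and their global existence comes from invariance of the Gibbs measure; see also Deng-Nahmod-Yue \cite{DNY}. To our knowledge, the mean-field limit of \eqref{sys0} at this regularity has remained open, even at equilibrium.

Equation \eqref{mf0} was introduced by de Suzzoni \cite{dS}, who proved its global well-posedness on $\T^2$ in $L^2(\Omega;H^1)$; see also \cite{CdS}. It is the random field form of the Hartree equation for density matrices. For that equation, Lewin-Sabin \cite{LS} used a relative free energy to construct global solutions near homogeneous equilibria; see \cite{CHP,HH} for singular interactions. The equilibria in these works have finite density $\E|u(x)|^2$. Here the equilibrium has covariance $(1-\Delta)^{-1}$, and its density is infinite.

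\subsection{Main results on convergence of dynamics}

We give $\T^2$ total mass one and set $e_n=e^{in\cdot x}$, $\jb n=(1+|n|^2)^{1/2}$ and $H=1-\Delta$. For real $M\ge2$, let $P_M$ be the projection onto frequencies $|n|\le M$, let $P_{>M}=1-P_M$, and let $\sigma_M=\sum_{|n|\le M}\jb n^{-2}\sim\log M$. The Gaussian free field $\mu$ is the law on $H^{-1}=H^{-1}(\T^2)$ of
\[
W=\sum_{n\in\Z^2}\jb n^{-1}g_ne_n ,
\]
where the $g_n$ are independent complex Gaussians with $\E|g_n|^2=1$. We write $\Ent(F|\nu)=\int\log\frac{dF}{d\nu}\,dF$ and $\CC_T=C([0,T];H^{-1})$.

One notation covers both equations. A \emph{field} is an element $u\in L^2(S;H^{-1})$, where $S$ is a probability space, and $\Av$ is the average over $S$. A vector $\uu=(u_1,\dots,u_N)$ is a field on $S=\{1,\dots,N\}$ with the uniform measure. For \eqref{mf0}, $S$ is arbitrary and $\Av=\E$. The renormalized density is
\[
V_M(u)=\Av|P_Mu|^2-\sigma_M .
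\]
The Wick-ordered nonlinearity and potential energy of the system are
\begin{equation}\label{NR}
\NN_M(\uu)=\Big(V_M(\uu)-\frac{\sigma_M}N\Big)P_M\uu,\qquad
R_M(\uu)=\frac N2\int\Big(V_M(\uu)-\frac{\sigma_M}N\Big)^2dx-\frac{N+1}{2N}\sigma_M^2 .
\end{equation}
As $M\to\infty$, they converge in $L^p(\muN)$, $p<\infty$, to limits $\NN\in(H^{-1})^N$ and $R\in\R$; see Subsection \ref{SS:gibbs}. The renormalized $\mathrm{SLSM}_N$ and its Gibbs measure are
\begin{equation}\label{sys}
i\dt\uu=H\uu+\NN(\uu),\qquad d\rho_N=Z_N^{-1}e^{-R}\,d\muN .
\end{equation}
All equations are understood in Duhamel form. The Galerkin approximation
\begin{equation}\label{sysL}
i\dt\uu=H\uu+P_\Lambda\NN_\Lambda(\uu)
\end{equation}
is a finite-dimensional Hamiltonian system together with a free flow. It conserves $\sum_j\|P_\Lambda u_j\|_{L^2}^2$, so it is global, and it preserves $d\rho_{N,\Lambda}=Z_{N,\Lambda}^{-1}e^{-R_\Lambda}d\muN$. Let $\PP_{N,\Lambda}$ be the law of its stationary solution on $C(\R_+;H^{-1})^N$.

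\begin{proposition}[Gibbs dynamics for $\mathrm{SLSM}_N$]\label{P:gibbs}
For each $N$, the family $\{\PP_{N,\Lambda}\}_\Lambda$ is tight. Under any limit point $\PP_N$ as $\Lambda\to\infty$, the path $\uu$ solves \eqref{sys} almost surely, and $\uu(t)$ has law $\rho_N$ for every $t\ge0$.
\end{proposition}

The proof is the compactness argument of \cite{BTT,OT}. We fix \emph{any} such $\PP_N$. For $F\ll\muN$, the solution with initial law $F$ is the process with law
\[
d\PP_N^F=\frac{dF}{d\rho_N}(\uu(0))\,d\PP_N .
\]
For $N=1$ the Galerkin approximations converge almost surely \cite{Bou}, and this is Bourgain's solution. We neither prove nor need uniqueness of $\PP_N$ for $N\ge2$.

Next we turn to the limit equation. If the law of a field $u$ has finite entropy with respect to $\mu$, then $V(u)=\lim_MV_M(u)$ exists in $L^2(\T^2)$, and $V(u)u=\lim_MV(u)P_Mu$ exists in $L^2(S;H^{-1})$; see Lemma \ref{L:ent}. The renormalized mean-field NLS is
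\begin{equation}\label{mf}
i\dt u=Hu+V(u)u .
\end{equation}

\begin{theorem}[Global well-posedness for the mean-field NLS]\label{T:gwp}
Let $u_0$ be a field with $\Ent(\Law u_0|\mu)<\infty$. For every $T>0$, equation \eqref{mf} has a unique solution $u\in L^2(S;\CC_T)$ with $u(0)=u_0$ and $\sup_{t\le T}\Ent(\Law u(t)|\mu)<\infty$. The free energy
\[
\Ent(\Law u(t)|\mu)+\tfrac12\|V(u(t))\|_{L^2}^2
\]
is conserved.
\end{theorem}

For example, one may take $u_0=W+v$ with $v\in L^2(S;H^1)$ independent of $W$. The law of the solution depends only on $f=\Law u_0$. We denote it by $\mathbf f$, a measure on $\CC_T$, and we write $f_t=\Law u(t)$.

We can now state the first convergence result. Let $\mathcal W$ be the quadratic Wasserstein distance on $H^{-1}$ or on $\CC_T$, and let
\[
m_0^N=\frac1N\sum_j\delta_{u_j(0)},\qquad \mathbf m^N=\frac1N\sum_j\delta_{u_j|_{[0,T]}} .
\]

\begin{theorem}[Convergence for data of finite entropy]\label{T:gen}
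Given $K,T,\varepsilon>0$, there are $C,\kappa>0$ and $\delta_0\in(0,1)$ with the following property. If $\Ent(f|\mu)\le K$, $\Ent(F|\muN)\le KN$ and $N^{-1}\le\delta\le\delta_0$, then
\begin{equation}\label{gen}
\PP_N^F\Big(\mathcal W(m_0^N,f)\le\delta\ \text{ and }\ \mathcal W(\mathbf m^N,\mathbf f)>C\delta^\kappa\Big)\le\varepsilon .
\end{equation}
Consequently, if $\Ent(F_N|\muN)=O(N)$ and $\mathcal W(m_0^N,f)\to0$ in probability under $F_N$, then $\mathcal W(\mathbf m^N,\mathbf f)\to0$ in probability under $\PP_N^{F_N}$.
\end{theorem}

The theorem applies to $F_N=f^{\otimes N}$ for every $f$ of finite entropy. It also applies to $F_N=\rho_N$ with $f=\mu$, in which case the limit is the free flow $e^{-itH}W$. In both cases the components are exchangeable. Hence any fixed number of them converge in law to independent solutions of \eqref{mf}, by \cite[Proposition 2.2]{Szn}.

Theorems \ref{T:gwp} and \ref{T:gen} follow from a single deterministic stability estimate, Proposition \ref{P:stab}, applied to a coupling in the manner of Dobrushin \cite{Dob}. The nonlinearity truncated at frequency $M$ is Lipschitz with constant $O(\log M)$, while the truncation error is $O(M^{-1/3})$. As in Yudovich's uniqueness argument \cite{Yud}, this suffices. We use a norm from the $I$-method \cite{CKSTT} and a sequence of cutoffs, as in Tolomeo \cite{Tol} and Gubinelli-Koch-Oh-Tolomeo \cite{GKOT}. The loss is only $\log M$ because the average over $S$ is taken before the supremum in $x$. This feature of the mean-field nonlinearity was used for energy bounds in \cite[Subsection 5.1]{CLL}. Our a priori bounds come instead from moments of order $N$ under the invariant measure. Such moments control events of probability $e^{-CN}$, and therefore remain useful far from equilibrium; see Section \ref{S:gen}.

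The exponent $\kappa$ deteriorates as $T$ grows. For Gaussian data, our second convergence result has no such loss.

\begin{theorem}[Convergence in relative entropy]\label{T:ent}
Let $\phi_0,w\in C^\infty(\T^2)$, with $w$ real and $H+w>0$. Let $f$ be the circular complex Gaussian measure with mean $\phi_0$ and covariance $(H+w)^{-1}$. Let $F_t^N$ be the law at time $t$ of the solution to \eqref{sys} with initial law $f^{\otimes N}$. For every $T>0$ there is $C=C(T,\phi_0,w)$ such that
\begin{equation}\label{ent}
\sup_{N\ge1}\ \sup_{0\le t\le T}\ \Ent\big(F_t^N\,\big|\,f_t^{\otimes N}\big)\le C .
\end{equation}
In particular, for $t\le T$, $1\le k\le N$ and measurable $\psi:H^{-1}\to[-1,1]$,
\begin{equation}\label{tv}
\big\|\Law(u_1(t),\dots,u_k(t))-f_t^{\otimes k}\big\|_{\mathrm{TV}}\le C\sqrt{\frac kN},\qquad
\E\Big|\frac1N\sum_j\psi(u_j(t))-\int\psi\,df_t\Big|^2\le\frac CN .
\end{equation}
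\end{theorem}

These data describe a thermal state in a potential $w$, which is removed at time zero, plus a coherent wave $\phi_0$. No smallness is assumed. The second rate in \eqref{tv} cannot be improved, since it is attained at $t=0$.

The proof, in Section \ref{S:ent}, uses the relative entropy method of Yau \cite{Yau} and Jabin-Wang \cite{JW}. As in the modulated free energy of Bresch-Jabin-Wang \cite{BJW}, we add a potential energy to the entropy. This cancels the term that contains the Laplacian. The remaining term is a quartic polynomial whose divergent contractions cancel each other. It need not have exponential moments, and we control its tail through the invariance of the Gibbs measure.

We close the introduction with two remarks.

\begin{remark}
The bound \eqref{ent} also holds for the Galerkin systems, uniformly in the cutoff; see Proposition \ref{P:entL}. For this estimate the limits $\Lambda\to\infty$ and $N\to\infty$ may therefore be taken at any relative speed.
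\end{remark}

\begin{remark}
The defocusing sign is used in Lemma \ref{L:nelson} and in the free energy bound. The dimension is used through $\sigma_M\sim\log M$ and $G\in L^6$, where $G$ is the Green function of $H$. Both facts fail on $\T^3$, and we prove nothing there. We also make no claim of uniformity in $T$.
\end{remark}

\section{Function spaces and preliminary lemmas}

Constants $C,c>0$, including those implicit in $\lesssim$, are independent of $N$, of the cutoffs, and of the moment exponent $p$ unless indicated. Inner products are antilinear in the first argument. For a field $u$, Sobolev norms include the average over $S$, and we set
\[
\|u\|_{H^s}^2=\Av\|u\|^2_{H^s(\T^2)},\qquad \|u\|_\infty^2=\sup_x\Av|u(x)|^2 .
\]

\subsection{Relative entropy}

Relative entropy is jointly weakly lower semicontinuous, and it satisfies
\begin{equation}\label{DV}
\E_FY\le\Ent(F|\nu)+\log\E_\nu e^Y,\qquad F(\mathcal A)\log\frac1{\nu(\mathcal A)}\le\Ent(F|\nu)+\log2 .
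\end{equation}
If $\ell=\log\frac{dF}{d\nu}$, then $\E_F\ell_+\le\Ent(F|\nu)+1$.

\begin{lemma}\label{L:transfer}
Let $\ell=\log\frac{dF}{d\nu}$, $p\ge1$ and $B>0$.

\textup{(i)} If $\E_\nu e^Y\le e^B$, then $\|Y_+\|_{L^p(F)}\le\|\ell_+\|_{L^p(F)}+B+Cp$.

\textup{(ii)} If $\|X\|_{L^q(\nu)}\le Bq(1+q/N)$ for all $q\ge2$, then
\[
\|X\|_{L^p(F)}\le CB\Big(p+\|\ell_+\|_{L^p(F)}+N^{-1}\big(p+\|\ell_+\|_{L^{2p}(F)}\big)^2\Big).
\]
\end{lemma}

\begin{proof}
For (i), note that $\E_Fe^{Y-\ell}\le e^B$, so $F(Y-\ell-B>y)\le e^{-y}$. For (ii), define $Y\ge0$ by $|X|=eBY(1+Y/N)$. Chebyshev's inequality with $q=y$ gives $\nu(Y>y)\le e^{-y}$ for $y\ge2$. Thus $\E_\nu e^{Y/2}\le C$, and we apply (i) with exponents $p$ and $2p$.
\end{proof}

\subsection{Gaussian polynomials}\label{SS:gauss}

Let $g$ be a standard Gaussian vector and $p\ge2$. We use three standard facts; see \cite{Jan} for Wick calculus and hypercontractivity.
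\begin{itemize}
\item[(G1)] A Hilbert-valued polynomial $Y$ of degree $m$ in $g$ satisfies $\|Y\|_{L^p}\le p^{m/2}\|Y\|_{L^2}$.
\item[(G2)] A linear map $\mathsf T$ into a Hilbert space satisfies $\|\mathsf Tg\|_{L^p}\le\|\mathsf Tg\|_{L^2}+C\sqrt p\,\|\mathsf T\|_{\mathrm{op}}$.
\item[(G3)] If $\mathsf t$ is a Hilbert-valued $m$-linear map and $g^1,\dots,g^m$ are independent copies of $g$, then $\|\!:\!\mathsf t(g,\dots,g)\!:\!\|_{L^p}\le m^{m/2}\|\mathsf t(g^1,\dots,g^m)\|_{L^p}$.
\end{itemize}
Here (G2) is Gaussian concentration, and (G3) follows by conditioning on $m^{-1/2}\sum_ig^i$.

Fix $\Lambda<\infty$ and let $E=P_\Lambda L^2$. Let $g,g_1,\dots,g_N$ be independent standard complex Gaussian vectors in $E$. A \emph{Gaussian field of size $B$} is
\[
\xi=\xi_0+H^{-1/2}\mathsf Tg,\qquad \|\xi_0\|_{H^1}+\|\mathsf T\|_{\mathrm{op}}\le B,
\]
where $\xi_0\in E$ and $\mathsf T:E\to E$ is complex linear. Let $\xi_j$ be the same expression with $g_j$ in place of $g$. For two such fields, put
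\[
\zeta[\xi',\xi]=\frac1N\sum_j\overline{\xi_j'}\,\xi_j-\E\big[\overline{\xi'}\xi\big].
\]
We denote the Wick product by $\diamond$. Take $\zeta=\zeta[\xi,\xi]$ and $\zeta'=\zeta[\xi',\xi]$, and let
\[
s=\E|\xi-\xi_0|^2,\qquad \theta=\E\big[\overline{(\xi'-\xi_0')}(\xi-\xi_0)\big].
\]
Contractions occur only between terms with the same index $j$. Summing the two single contractions and the double contraction, we get, pointwise in $x$,
\begin{align}
N\zeta\zeta'&=N\zeta\diamond\zeta'+s\big(\zeta'+\E[\overline{\xi'}\xi]\big)+\theta\big(\zeta+|\xi_0|^2\big),\label{wick1}\\
N\zeta^2&=N\zeta\diamond\zeta+2s\zeta+s^2+2s|\xi_0|^2.\label{wick2}
\end{align}
We also set $G_M=\sum_{|n|\le M}\jb n^{-2}e_n$. By the Hausdorff-Young inequality,
\begin{equation}\label{green}
\|G_M\|_{L^6}\le C,\qquad \|G_\Lambda-G_M\|_{L^2}\le CM^{-1}\quad(M\le\Lambda).
\end{equation}

The next lemma improves on (G1) when $N$ is large. It is in the spirit of Lata\l a's moment estimates \cite{Lat}, and we give a direct proof.

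\begin{lemma}\label{L:chaos}
Let $\xi^1,\dots,\xi^4$ be Gaussian fields of size $B$, and let $\|r\|_{L^2}\le B$. Put $\zeta=\zeta[\xi^1,\xi^2]$ and $\zeta'=\zeta[\xi^3,\xi^4]$. Then, for $p\ge2$,
\[
\Big\|N\int\zeta\diamond\zeta'\,dx\Big\|_{L^p}\le C_B\,p\Big(1+\frac pN\Big),\qquad
\Big\|\int r\zeta\,dx\Big\|_{L^p}\le C_B\,p .
\]
Each bound gains a factor $M^{-1/2}$ if one of the fields appearing in it is replaced by $P_{>M}\xi^i$.
\end{lemma}

\begin{proof}
For a real-multilinear form $\mathsf t$ on $E$, let $|\mathsf t|$ be its $L^2$ norm when evaluated at independent copies of $g$. Up to a constant, this is the Hilbert-Schmidt norm. The form
\[
\int\overline{H^{-1/2}g^1}\;H^{-1/2}g^2\;\overline{H^{-1/2}g^3}\;H^{-1/2}g^4\,dx
\]
has $|\mathsf t|^2=\int G_\Lambda^4\le C$. With $P_{>M}$ in one slot, it has $|\mathsf t|^2=\int G_\Lambda^3(G_\Lambda-G_M)\le CM^{-1}$. Composing a slot with $\mathsf T$, or filling it with $H^{1/2}\xi_0$, multiplies $|\mathsf t|$ by at most $CB$. Hence $N\int\zeta\diamond\zeta'$ is a sum of nine terms
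\[
\frac1N\sum_{j,k}:\!\mathsf t(g_j,g_j,g_k,g_k)\!:
\]
with $|\mathsf t|\le C_B$, respectively $|\mathsf t|\le C_BM^{-1/2}$. In some of them one argument $g_j$, or one argument $g_k$, or both, are absent.

By (G3), it suffices to bound $Y=N^{-1}\sum_{j,k}\mathsf t(g_j^1,g_j^2,g_k^3,g_k^4)$. Put
\[
Y_1^2=\frac1{N^2}\sum_{j,k}|\mathsf t(\cdot,g_j^2,\cdot,g_k^4)|^2,\qquad
Y_2^2=\frac1N\sum_k|\mathsf t(\cdot,\cdot,\cdot,g_k^4)|^2 .
\]
Given $g^2$ and $g^4$, the variable $Y$ is bilinear in $(g^1,g^3)$ with $L^2$ norm $Y_1$. So $\|Y\|_{L^p}\le p\|Y_1\|_{L^p}$ by (G1). Given $g^4$, the variable $Y_1$ is the norm of a Gaussian vector made of $N$ independent, identically distributed blocks. Its $L^2$ norm is $Y_2$, so the operator norm in (G2) is at most $CN^{-1/2}Y_2$. Therefore
\[
\|Y_1\|_{L^p}\le\big(1+C\sqrt{p/N}\big)\|Y_2\|_{L^p},\qquad \|Y_2\|_{L^p}\le\big(1+C\sqrt{p/N}\big)|\mathsf t| ,
\]
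where the second bound follows in the same way. When an argument is absent, we skip the corresponding step. This proves the first estimate.

The form $\int r\,\overline{H^{-1/2}g^1}H^{-1/2}g^2dx$ has $|\mathsf t|^2\le\|r\|_{L^2}^2\|G_\Lambda\|_{L^2}^2$. With $P_{>M}$ in one slot, one factor $G_\Lambda$ becomes $G_\Lambda-G_M$. The second estimate then follows from (G3) and (G1).
\end{proof}

The following is Nelson's bound \cite{Nel}, uniformly in $N$. For the real free field, see \cite{DS}.

\begin{lemma}\label{L:nelson}
Let $\xi$ have size $B$, let $\zeta=\zeta[\xi,\xi]$, and let $r$ be real with $\|r\|_{L^2}\le B$. Then
\[
\mathcal R=\frac N2\int\zeta\diamond\zeta\,dx+\int r\zeta\,dx
\]
satisfies $\E e^{-q\mathcal R}\le C_{B,q}$ for every $q>0$.
\end{lemma}

\begin{proof}
Define $\mathcal R_M$, $\zeta_M$ and $s_M$ with $P_M\xi$ in place of $\xi$. Then $s_M\le B^2\sigma_M$. By \eqref{wick2} and completion of the square,
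\[
\mathcal R_M=\int\Big(\frac N2\zeta_M^2+(r-s_M)\zeta_M-\frac{s_M^2}2-s_M|P_M\xi_0|^2\Big)dx\ge-C_1\log^2M .
\]
Lemma \ref{L:chaos} gives $\|\mathcal R-\mathcal R_M\|_{L^p}\le Cp^2M^{-1/2}$. Hence $|\mathcal R-\mathcal R_M|>1$ has probability at most $C\exp(-cM^{1/4})$. For large $y$, choose $M$ with $C_1\log^2M=y-1$. Then $\mathcal R<-y$ has probability at most $C\exp(-ce^{c\sqrt y})$, which proves the claim.
\end{proof}

\subsection{The Gibbs dynamics}\label{SS:gibbs}

Take $\xi=P_\Lambda W$. By \eqref{NR} and \eqref{wick2}, we have $R_\Lambda=\frac N2\int\zeta\diamond\zeta$ under $\muN$. Lemmas \ref{L:chaos} and \ref{L:nelson} show that $R_\Lambda\to R$ and $e^{-R_\Lambda}\to e^{-R}$ in every $L^p$. Thus $\rho_{N,\Lambda}\to\rho_N$ in total variation. With Jensen's inequality, they also give
\begin{equation}\label{gibbs}
\|R_\Lambda\|_{L^p(\muN)}\le Cp\Big(1+\frac pN\Big),\qquad 1\le Z_{N,\Lambda}\le C,\qquad
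\Big\|\frac{d\rho_{N,\Lambda}}{d\muN}\Big\|_{L^4(\muN)}\le C,
\end{equation}
including for $\Lambda=\infty$.

The $j$th component of $\NN_M$ is $N^{-1}\sum_k:\!|P_Mu_k|^2P_Mu_j\!:$. By Wick's formula, for $M\le\Lambda$,
\begin{equation}\label{cov}
\E\big[\NN_{\Lambda,j}(x)\overline{\NN_{M,j}(y)}\big]=\frac{N+1}{N^2}\,G_M(x-y)^3 .
\end{equation}
So $\E\|\NN_\Lambda-\NN_M\|_{H^{-1}}^2\le2\int G_\infty(G_\Lambda^3-G_M^3)\le CM^{-1}$ by \eqref{green}. By (G1),
\begin{equation}\label{Nconv}
\big\|\,\|\NN_\Lambda-\NN_M\|_{H^{-1}}\big\|_{L^p(\muN)}\le Cp^{3/2}M^{-1/2},\qquad M\le\Lambda\le\infty .
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:gibbs}]
Since $\jb n^{-2}\in\ell^{9/8}$, Young's inequality shows that the Fourier coefficients of $G_\Lambda^3$ are bounded in $\ell^{3/2}$. Since $\jb n^{-1}\in\ell^3$, it follows from \eqref{cov}, (G1) and \eqref{gibbs} that $\NN_\Lambda$ is bounded in $L^2(\rho_{N,\Lambda};H^{-1/2})$. By stationarity, $e^{itH}\uu(t)$ is bounded in $L^2(\PP_{N,\Lambda};C^{1/2}([0,T];H^{-1/2}))$ for each $T$. This gives tightness. Any limit point has marginals $\rho_N$.

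Fix $t$ and $M$. The quantity
\[
\Big\|\uu(t)-e^{-itH}\uu(0)+i\int_0^te^{-i(t-t')H}\NN_M(\uu(t'))\,dt'\Big\|_{H^{-1}}
\]
is a continuous function of the path. For $\Lambda\ge3M$, its $\PP_{N,\Lambda}$-expectation is at most $CtM^{-1/2}$, by \eqref{gibbs} and \eqref{Nconv}. The same bound holds under $\PP_N$, and we let $M\to\infty$.
\end{proof}

\section{Global well-posedness for the mean-field NLS}

In this section we prove a stability estimate that applies to both equations, and then deduce Theorem \ref{T:gwp}.

\subsection{A stability estimate with logarithmic loss}

For $M\ge2$ and a field $u$, set $\|u\|_{(M)}=\|(1-M^{-2}\Delta)^{-1/2}u\|_{L^2}$. This norm increases with $M$, is bounded by $\|u\|_{L^2}$, and satisfies
\[
\|u\|_{H^{-1}}\le\|u\|_{(M)}\le M\|u\|_{H^{-1}},\qquad \|P_Mu\|_{L^2}\le2\|u\|_{(M)} .
\]
We define
\[
\TT_M(u)=V_M(u)P_{M^2}u,\qquad \Theta_M(u)=\sigma_M+\|P_Mu\|_\infty^2+\|P_{M^2}u\|_\infty^2 .
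\]

\begin{lemma}\label{L:lip}
There is an absolute constant $C_0\ge1$ such that, for fields $u,v$ on the same space and $M\le L\le M^2$,
\begin{align}
\|\TT_M(u)-\TT_M(v)\|_{(M)}&\le C_0\big(\Theta_M(u)+\Theta_M(v)\big)\|u-v\|_{(M)},\label{lip}\\
\|\TT_L(u)-\TT_M(u)\|_{(M)}&\le\|V_L(u)-V_M(u)\|_{L^2}\|P_{L^2}u\|_\infty+C_0M\Theta_M(u)\|P_{>M^2}u\|_{H^{-1}}.\label{step}
\end{align}
\end{lemma}

\begin{proof}
The norm dual to $\|\cdot\|_{(M)}$ is $(\|\cdot\|_{L^2}^2+M^{-2}\|\nabla\cdot\|_{L^2}^2)^{1/2}$. The function $V_M(u)$ has frequencies at most $2M$ and is bounded by $\Theta_M(u)$. By Bernstein's inequality and duality, multiplication by it has norm at most $C\Theta_M(u)$ for $\|\cdot\|_{(M)}$. Now write
\[
\TT_M(u)-\TT_M(v)=V_M(u)P_{M^2}(u-v)+\big(V_M(u)-V_M(v)\big)P_{M^2}v .
\]
By the Cauchy-Schwarz inequality on $S$, the $L^2$ norm of the second term is at most
\[
\big(\|P_Mu\|_\infty+\|P_Mv\|_\infty\big)\|P_M(u-v)\|_{L^2}\|P_{M^2}v\|_\infty .
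\]
This gives \eqref{lip}. For \eqref{step}, use $\TT_L-\TT_M=(V_L-V_M)P_{L^2}u+V_M(P_{L^2}-P_{M^2})u$.
\end{proof}

Given $B\ge1$ and $T,\delta>0$, put $J=\lceil24C_0BT\rceil$, $\tau=T/J\le1$, and
\[
I_k=[k\tau,(k+1)\tau],\qquad M_k=\delta^{-(3/4)^{k+1}},\qquad 0\le k<J .
\]
We always take $\delta\le\delta_0(B,T)$, so that all $M_k\ge2$. Suppose that $i\dt u=Hu+\FF$ on $[0,T]$, with $\FF\in L^1([0,T];L^2(S;H^{-1}))$. We call $u$ \emph{$(B,\delta)$-admissible} if, for every $k<J$,
\begin{equation}\label{adm}
\int_{I_k}\Theta_{M_k}(u)\,dt\le B\tau\log M_k,\qquad
\int_{I_k}\|\FF-\TT_{M_k}(u)\|_{(M_k)}\,dt\le BM_k^{-1/3}.
\end{equation}

\begin{proposition}\label{P:stab}
Let $u,v$ be $(B,\delta)$-admissible on the same space $S$, with $\|u(0)-v(0)\|_{H^{-1}}\le\delta$. Then
\[
\|u-v\|_{L^2(S;\CC_T)}\le(1+2BJ)\,\delta^\kappa,\qquad \kappa=\tfrac14(3/4)^J .
\]
\end{proposition}

\begin{proof}
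Let $\FF,\FF'$ be the two forcings, and put
\[
Y_k(t)=\|u(0)-v(0)\|_{(M_k)}+\int_0^t\|\FF-\FF'\|_{(M_k)}\,dt' .
\]
Since $e^{-itH}$ preserves these norms, $\|u(t)-v(t)\|_{(M_k)}\le Y_k(t)$. We apply \eqref{lip}, \eqref{adm} and Gronwall's inequality on $I_k$. As $2C_0B\tau\le\frac1{12}$, we obtain
\[
Y_k((k+1)\tau)\le M_k^{1/12}\big(Y_k(k\tau)+2BM_k^{-1/3}\big).
\]
We have $Y_0(0)\le M_0\delta=M_0^{-1/3}$, $Y_{k+1}\le Y_k$, and $M_k^{-1/4}=M_{k+1}^{-1/3}$. By induction,
\[
Y_k((k+1)\tau)\le\big(1+2B(k+1)\big)M_k^{-1/4}.
\]
Finally, $\|u-v\|_{L^2(S;\CC_T)}\le Y_{J-1}(T)$ by Minkowski's inequality.
\end{proof}

\subsection{Fields of finite entropy}

We need the truncated equation
\begin{equation}\label{mfL}
i\dt u=Hu+P_\Lambda\big(V_\Lambda(u)P_\Lambda u\big).
\end{equation}
The next lemma gives the bounds in \eqref{adm} for both \eqref{mf} and \eqref{mfL}.

\begin{lemma}\label{L:ent}
Let $\Ent(\Law u|\mu)\le K$. Then
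\begin{equation}\label{D}
\Av\big[\hat u(n)\overline{\hat u(n')}\big]=\jb n^{-1}\jb{n'}^{-1}(\delta_{nn'}+D_{nn'}),\qquad \|D\|_{\HS}\le2K+1 .
\end{equation}
The limits $V(u)$ and $V(u)u$ exist. With $C=C(K)$, for $M\ge2$ and $\Lambda\ge M^2$, we have
\begin{gather}
\Theta_M(u)\le C\log M,\qquad \|V(u)-V_M(u)\|_{L^2}\le CM^{-1/2},\qquad \|V_M(u)\|_{L^2}\le C,\label{e1}\\
\|V(u)u-\TT_M(u)\|_{(M)}+\|P_\Lambda(V_\Lambda(u)P_\Lambda u)-\TT_M(u)\|_{(M)}\le CM^{-1/3}.\label{e2}
\end{gather}
\end{lemma}

\begin{proof}
Let $A$ be a finite Hermitian matrix with $\|A\|_{\HS}\le\frac12$, and let $g=H^{1/2}W$. Then
\[
\log\E e^{\langle g,Ag\rangle-\Tr A}=-\Tr\big(\log(1-A)+A\big)\le\tfrac14 .
\]
By \eqref{DV}, $\Tr(AD)\le K+\frac14$, which proves \eqref{D}. The operator bound $1+D\le C$ gives $\|P_Mu\|_\infty^2\le C\sigma_M$ and $\|P_{>M}u\|_{H^{-1}}\le CM^{-1}$.

For $L\ge M$, the $k$th Fourier coefficient of $V_L-V_M$ is bounded by
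\[
\Big(\sum_n|D_{n+k,n}|^2\Big)^{1/2}\Big(\sum_{\max(|n|,|n+k|)>M}\jb n^{-2}\jb{n+k}^{-2}\Big)^{1/2}.
\]
By the Cauchy-Schwarz inequality, the last factor is at most $CM^{-1/2}$, uniformly in $k$. Summing the squares over $k$, we get $\|V_L-V_M\|_{L^2}\le CM^{-1/2}$. Hence $V$ exists and \eqref{e1} holds.

Now \eqref{step} gives $\|\TT_L-\TT_M\|_{(M)}\le CM^{-1/2}\log M$ for $M\le L\le M^2$. Summing along $M,M^2,M^4,\dots$, we find $\|\TT_L-\TT_M\|_{(M)}\le CM^{-1/3}$ for all $L\ge M$. So $\TT_L$ converges in $L^2(S;H^{-1})$. Its limit is $V(u)u$, because $\|VP_{L^2}u-\TT_L\|_{L^2}\le CL^{-1/2}\sqrt{\log L}$. Finally,
\[
P_\Lambda(V_\Lambda P_\Lambda u)-\TT_{\sqrt\Lambda}=(V_\Lambda-V_{\sqrt\Lambda})P_\Lambda u-P_{>\Lambda}(V_\Lambda P_\Lambda u).
\]
The right-hand side has $(M)$-norm at most $C(\Lambda^{-1/4}+M/\Lambda)\sqrt{\log\Lambda}\le CM^{-1/3}$. This proves \eqref{e2}.
\end{proof}

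\begin{proof}[Proof of Theorem \ref{T:gwp}]
By Lemma \ref{L:ent}, two solutions in the stated class are $(B,\delta)$-admissible for some $B$ and all small $\delta$. Proposition \ref{P:stab} then gives uniqueness.

For existence, note that \eqref{mfL} is an ordinary differential equation in $L^2(S;E)$, $E=P_\Lambda L^2$, together with a free flow. It conserves $\|P_\Lambda u\|_{L^2}$ and $\|P_\Lambda u\|_{H^1}^2+\frac12\|V_\Lambda(u)\|_{L^2}^2$, so it has a global solution $u^\Lambda$. Since $V_\Lambda(u^\Lambda)$ does not depend on the point of $S$, we have $u^\Lambda(t)=U(t)u^\Lambda(0)$ for a deterministic operator $U(t)$. This operator is unitary on $E$ and equals $e^{-itH}$ on $E^\perp$. It therefore preserves the product of Lebesgue measure on $E$ and the free field on $E^\perp$. So $\Ent(\Law u^\Lambda|\mu)-\|P_\Lambda u^\Lambda\|_{H^1}^2$ is constant in time, and hence
\begin{equation}\label{free}
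\Ent(\Law u^\Lambda(t)|\mu)+\tfrac12\|V_\Lambda(u^\Lambda(t))\|_{L^2}^2\quad\text{is conserved.}
\end{equation}

Take $u^\Lambda(0)=u_0$. By \eqref{free} and Lemma \ref{L:ent}, $u^\Lambda$ is $(B,\delta)$-admissible for a fixed $B$ whenever $\Lambda^{-2/3}\le\delta\le\delta_0$. Thus $u^\Lambda$ is Cauchy in $L^2(S;\CC_T)$. Its limit $u$ has bounded entropy by lower semicontinuity. The maps $\TT_M$ and $V_M$ are continuous on $L^2(S;H^{-1})$. Together with \eqref{e1} and \eqref{e2}, this shows that the forcing in \eqref{mfL} converges boundedly to $V(u)u$, and that $V_\Lambda(u^\Lambda(t))\to V(u(t))$ in $L^2$. Hence $u$ solves \eqref{mf}.

By \eqref{free} and lower semicontinuity, the free energy at time $t$ is at most its initial value. We get the reverse inequality by applying this fact, and uniqueness, to the solution $t'\mapsto\overline{u(t-t')}$.
\end{proof}

The same argument gives $u^\Lambda\to u$ in $L^2(S;\CC_T)$ whenever the data $u^\Lambda(0)$ have bounded entropy and converge to $u_0$ in $L^2(S;H^{-1})$. We use this in Section \ref{S:ent}.

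\section{Convergence for data of finite entropy}\label{S:gen}

Here we prove Theorem \ref{T:gen}. The main step is to show that the system satisfies \eqref{adm} outside an event of exponentially small probability.

\begin{lemma}\label{L:mom}
For $2\le M\le N$,
\[
\|\Theta_M\|_{L^{2N}(\muN)}\le C\log M,\qquad \big\|\,\|\NN-\TT_M\|_{(M)}\big\|_{L^{2N}(\muN)}\le CM^{-1/3}.
\]
\end{lemma}

\begin{proof}
Let $\WW$ have law $\muN$, and let $p=8N$. We claim the following bounds in $L^p(\muN)$, whenever all the cutoffs involved lie in $[2,N^{12}]$:
\begin{equation}\label{basic}
\|P_L\WW\|_\infty\lesssim\sqrt{\log L},\qquad \|P_{>L}\WW\|_{H^{-1}}\lesssim\frac1L,\qquad
\|V_{L^2}-V_L\|_{L^2}\lesssim\frac{\sqrt{\log L}}L+\frac{\log L}{\sqrt N}.
\end{equation}
For each $x$, (G2) bounds the $L^p$ norm of $(\Av|P_L\WW(x)|^2)^{1/2}$ by $\sqrt{\sigma_L}(1+C\sqrt{p/N})$. Bernstein's inequality from $L^p_x$ to $L^\infty_x$ costs a factor $CL^{2/p}\le C$. This gives the first bound. The second follows directly from (G2).

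For the third, let $\WW'$ be an independent copy of $\WW$. Put $\mathbf Z=(P_{L^2}-P_L)\WW$, and define $\mathbf Z'$ likewise. By (G3), it suffices to estimate
\[
\Av\big[\overline{P_{L^2}\WW}\,\mathbf Z'\big]+\Av\big[\overline{\mathbf Z}\,P_L\WW'\big].
\]
Given $\WW$, the first term is a Gaussian vector in $L^2(\T^2)$. Its mean square norm is at most $N^{-1}\sigma_{L^2}\|P_{L^2}\WW\|_\infty^2$. Its operator norm in (G2) is at most $N^{-1/2}L^{-1}\|P_{L^2}\WW\|_\infty$. So (G2) and the first bound in \eqref{basic} give the claim. The second term is treated in the same way, given $\WW'$.

The estimate for $\Theta_M$ now follows from \eqref{basic}. Choose $\Lambda=M^{2^a}\in[N^6,N^{12})$ with $a$ an integer. For $L^4\le\Lambda$, we deduce from \eqref{step}, \eqref{basic} and H\"older's inequality that
\[
\|\TT_{L^2}-\TT_L\|_{(L)}\lesssim L^{-1}\log L+N^{-1/2}(\log L)^{3/2}\quad\text{in }L^{2N}(\muN).
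\]
Summing over $L=M,M^2,M^4,\dots$ bounds $\|\TT_{\sqrt\Lambda}-\TT_M\|_{(M)}$ by $CM^{-1}\log M+CN^{-1/2}(\log N)^{3/2}$. Next,
\[
\NN_\Lambda-\TT_{\sqrt\Lambda}=\big(V_\Lambda-V_{\sqrt\Lambda}-\sigma_\Lambda/N\big)P_\Lambda\WW
\]
is bounded in $L^{2N}(\muN;L^2)$ by $CN^{-1/2}(\log N)^{3/2}$. Lastly, \eqref{Nconv} bounds $\|\NN-\NN_\Lambda\|_{(M)}$ by $CMN^{3/2}\Lambda^{-1/2}\le CN^{-1/2}$. Since $M\le N$, the sum of the three bounds is at most $CM^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:gen}]
Let $B$ be large, and let $N^{-1}\le\delta\le\delta_0(B,T)$. Then $N\ge2$ and $2\le M_k\le N$. Let $\mathcal A$ be the event that $\uu$, with forcing $\NN(\uu)$, is not $(B,\delta)$-admissible.

By the Cauchy-Schwarz inequality and \eqref{gibbs}, every $Y$ satisfies $\|Y\|_{L^N(\rho_N)}\le C\|Y\|_{L^{2N}(\muN)}$. We combine this with Lemma \ref{L:mom}, Minkowski's inequality in time and Chebyshev's inequality. Each of the $2J$ conditions in \eqref{adm} then fails with $\PP_N$-probability at most $(C/B)^N$. Since $J\le C_TB$ and $N\ge2$,
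\[
\PP_N(\mathcal A)\le\big(C_TB^{-1/2}\big)^N .
\]
Next, $d\muN/d\rho_N=Z_Ne^R$ and $\|R\|_{L^N(\muN)}\le CN$. Splitting according to whether $R(\uu(0))>\lambda N$, we obtain
\[
\PP_N^{\muN}(\mathcal A)\le(C/\lambda)^N+Ce^{\lambda N}\big(C_TB^{-1/2}\big)^N .
\]
We choose first $\lambda$ and then $B$, depending only on $K,T,\varepsilon$, so that the right-hand side is at most $e^{-(K+1)N/\varepsilon}$. The entropy of $\PP_N^F$ relative to $\PP_N^{\muN}$ equals $\Ent(F|\muN)\le KN$. Hence \eqref{DV} gives $\PP_N^F(\mathcal A)\le\varepsilon$.

Let $v$ be the solution to \eqref{mf} on the probability space $(H^{-1},f)$ whose initial datum is the identity map. By Theorem \ref{T:gwp} and Lemma \ref{L:ent}, it is $(B,\delta)$-admissible, provided $B$ was also chosen large in terms of $K$.

Fix a path $\uu\notin\mathcal A$ with $\mathcal W(m_0^N,f)\le\delta$. An optimal coupling gives a probability measure on $S=\{1,\dots,N\}\times H^{-1}$, with uniform first marginal and second marginal $f$, such that $\Av\|u_j(0)-y\|_{H^{-1}}^2\le\delta^2$. We regard $\uu$ and $v$ as fields on $S$ through the two projections. This leaves the quantities in \eqref{adm} unchanged. Proposition \ref{P:stab} now gives $\mathcal W(\mathbf m^N,\mathbf f)\le(1+2BJ)\delta^\kappa$, which is \eqref{gen}. The last assertion follows by letting $N\to\infty$, then $\delta\to0$, and then $\varepsilon\to0$.
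\end{proof}

\section{Convergence in relative entropy}\label{S:ent}

In this section we prove Theorem \ref{T:ent}. Constants may depend on $T$, $\phi_0$ and $w$.

Let $f^\Lambda$ be the Gaussian measure with mean $P_\Lambda\phi_0$ and covariance $(H+P_\Lambda wP_\Lambda)^{-1}$. Let $f_t^\Lambda$ be its evolution under \eqref{mfL}, and let $F_t^\Lambda$ be the evolution of $(f^\Lambda)^{\otimes N}$ under \eqref{sysL}. The theorem will follow from the next estimate.

\begin{proposition}\label{P:entL}
We have $\Ent(F_t^\Lambda|(f_t^\Lambda)^{\otimes N})\le C$ for all $N\ge1$, $2\le\Lambda<\infty$ and $t\le T$.
\end{proposition}

We first recall the density of one Gaussian measure with respect to another. Let $\nu,\nu'$ have means $\phi,\phi'$ and inverse covariances $\mathsf H,\mathsf H'$, both between $cH$ and $CH$. Put
\[
\mathsf D=\mathsf H'^{-1/2}(\mathsf H-\mathsf H')\mathsf H'^{-1/2},\qquad \chi=\mathsf H'^{1/2}(\phi-\phi'),\qquad g=\mathsf H'^{1/2}(u-\phi').
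\]
Then
\[
\log\frac{d\nu}{d\nu'}=-\!:\!\langle g,\mathsf Dg\rangle\!:+\,2\Re\langle(1+\mathsf D)\chi,g\rangle-\langle\chi,(1+\mathsf D)\chi\rangle+\Tr\big(\log(1+\mathsf D)-\mathsf D\big).
\]
By symmetry in $\nu$ and $\nu'$, it follows that
\begin{equation}\label{gd}
\Big\|\log\frac{d\nu}{d\nu'}\Big\|_{L^2(\nu+\nu')}\le C(d+d^2),\qquad d=\|H^{-1/2}(\mathsf H-\mathsf H')H^{-1/2}\|_{\HS}+\|\phi-\phi'\|_{H^1}.
\end{equation}
Since $\sum_n\jb n^{-4}<\infty$, we also have $\|H^{-1/2}AH^{-1/2}\|_{\HS}\le C\|A\|_{\mathrm{op}}$. Thus $\Ent(f^\Lambda|\mu)\le C$, and $\Ent(f^\Lambda|f)\to0$ as $\Lambda\to\infty$.

The modes above $\Lambda$ are independent free fields under both measures in Proposition \ref{P:entL}. In Subsections \ref{SS:reg} and \ref{SS:mod}, we therefore restrict all measures and operators to $E=P_\Lambda L^2$. We write $P,\sigma,f_t,F_t,\rho$ for $P_\Lambda,\sigma_\Lambda,f_t^\Lambda,F_t^\Lambda,\rho_{N,\Lambda}$.

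\subsection{Uniform regularity of the mean-field solution}\label{SS:reg}

Let $V=V(t)$ be the potential in \eqref{mfL}, let $h=H+PVP$, and let $U$ be the propagator of $h$. Then $f_t$ is Gaussian, with mean $\phi=UP\phi_0$ and covariance $\gamma=U\gamma_0U^*$, where $\gamma_0=(H+PwP)^{-1}$. We define $A=\gamma^{-1}-h$.

\begin{lemma}\label{L:reg}
Uniformly in $\Lambda$ and $t\le T$, we have $cH\le\gamma^{-1}\le CH$ and
\[
\|V\|_{L^\infty}+\|\dt V\|_{L^\infty}+\|\phi\|_{H^3}+\|h\phi\|_{H^1}+\|A\|_{L^2\to L^2}+\|A\|_{H^1\to H^1}\le C .
\]
\end{lemma}

\begin{proof}
Let $Q=\gamma+|\phi\rangle\langle\phi|-H^{-1}$. Then $V=\sum_{n,n'}Q_{nn'}e_{n-n'}$, and
\begin{equation}\label{Q}
i\dt Q=[H,Q]+[PVP,Q]+[PVP,H^{-1}].
\end{equation}
For matrices and functions, set
\[
|Q|_m=\sum_{n,n'}\jb{n-n'}^m|Q_{nn'}|,\qquad |a|_m=\sum_k\jb k^m|\hat a(k)| .
\]
Then $|V|_m\le|Q|_m$. For $m\ge0$, we have
\begin{equation}\label{comm}
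\begin{split}
\big|[PaP,Q]\big|_m&\le C_m\big(|a|_0|Q|_m+|a|_m|Q|_0\big),\\
\big|[PaP,H^{-1}]\big|_m&\le C_*\sum_k\jb k^m\log\jb k\,|\hat a(k)| ,
\end{split}
\end{equation}
with $C_*$ absolute. The second bound uses $\sum_n|\jb{n+k}^{-2}-\jb n^{-2}|\le C_*\log\jb k$, which follows by splitting the sum at $|n|=2|k|$.

We check the initial data. With $\mathsf w=PwP$, we have $\gamma_0-H^{-1}=H^{-1}(\mathsf w\gamma_0\mathsf w-\mathsf w)H^{-1}$. All iterated commutators of $\mathsf w$ and $\gamma_0$ with $\nabla$ are bounded uniformly in $\Lambda$. So the entries of $\mathsf w\gamma_0\mathsf w-\mathsf w$ decay faster than any power of $\jb{n-n'}$, and $|Q(0)|_m\le C_m$ for all $m$. Moreover,
\[
i\dt Q(0)=[P(V(0)-w)P,\gamma_0]+\big[h(0),|P\phi_0\rangle\langle P\phi_0|\big],
\]
so \eqref{comm} gives $|\dt Q(0)|_m\le C_m$ as well.

By \eqref{free} and \eqref{D}, the matrix $H^{1/2}QH^{1/2}$ has bounded Hilbert-Schmidt norm. Also $\sum_{|k|\le M}\sum_n\jb n^{-2}\jb{n+k}^{-2}\le C\log^2M$. Hence $|Q|_0\le C\log M+M^{-1}|Q|_1$ for every $M\ge2$, and so
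\[
|Q|_0\le C\log(2+|Q|_1).
\]

Let $m(t)=3+C_*(T-t)$ and $y(t)=|Q(t)|_{m(t)}$. The term $[H,Q]$ only rotates the phases of the entries of $Q$. The contribution of the last term in \eqref{Q} to $y'$ is absorbed by the derivative of the weight. Therefore, almost everywhere,
\[
y'\le C|Q|_0\,y\le Cy\log(2+y).
\]
Thus $y\le C$ on $[0,T]$. Differentiating \eqref{Q} in time and arguing in the same way, we find that $y_1=|\dt Q|_{m(t)}$ satisfies $y_1'\le Cyy_1$. We conclude that $|V|_3+|\dt V|_3\le C$.

Multiplication by $V$ and by $\dt V$ is thus bounded on $H^s$ for $0\le s\le3$. By Gronwall's inequality, so are $U$ and $U^*$. This gives the bounds on $\phi$, $h\phi$ and $\gamma^{-1}=U\gamma_0^{-1}U^*$. The bounds on $A$ follow from
\[
U^*AU=P(w-V(0))P-\int_0^tU^*P(\dt V)PU\,dt' .\qedhere
\]
\end{proof}

\subsection{The modulated free energy}\label{SS:mod}

For $u\in E$, put $z=u-\phi$ and $b=Az-h\phi$, so that
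\begin{equation}\label{b}
\gamma^{-1}z=hu+b .
\end{equation}
Under $f_t$ we can write $z=\gamma^{1/2}g$. By Lemma \ref{L:reg}, $u$ and $b$ are then Gaussian fields of bounded size. In the notation of Subsection \ref{SS:gauss}, we define the following polynomials of $\uu\in E^N$:
\[
\zeta=\zeta[u,u]=V_\Lambda(\uu)-V,\qquad \zeta'=\zeta[b,u],\qquad \eta=\zeta-\frac\sigma N,\qquad X_t=2N\Im\int\eta\,\zeta'\,dx .
\]
The expectation $\E_{f_t}[\overline{\gamma^{-1}z(x)}\,u(x)]=\dim E$ is real. By \eqref{b}, this gives
\begin{equation}\label{mean}
2\Im\E_{f_t}[\bar bu]=2\Im\E_{f_t}[\bar u\,hu]=\dt V .
\end{equation}

\begin{lemma}\label{L:id}
Along every solution to \eqref{sysL},
\[
\frac d{dt}\Big(\sum_j\langle z_j,\gamma^{-1}z_j\rangle+\frac N2\int\eta^2dx\Big)=X_t .
\]
\end{lemma}

\begin{proof}
Equation \eqref{sysL} reads $i\dt u_j=hu_j+P(\eta u_j)$. Hence $\dt(U^*z_j)=-iU^*P(\eta u_j)$. Since $\gamma^{-1}=U\gamma_0^{-1}U^*$, we get from \eqref{b} that
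\[
\frac d{dt}\sum_j\langle z_j,\gamma^{-1}z_j\rangle=2\int\eta\sum_j\Im\big(\overline{(hu_j+b_j)}\,u_j\big)\,dx .
\]
Since $\langle\eta u_j,P(\eta u_j)\rangle$ is real, we also have
\[
\frac d{dt}\,\frac N2\int\eta^2dx=\int\eta\Big(2\sum_j\Im(\overline{u_j}\,hu_j)-N\dt V\Big)dx .
\]
The terms containing $hu_j$ cancel in the sum, and \eqref{mean} identifies the rest as $X_t$.
\end{proof}

We next remove the divergent constants. The variance $s=\E_{f_t}|z|^2$ equals $\sigma+r$, where $r=V-|\phi|^2$. By Lemma \ref{L:reg}, $r$ and $\dt r=\dt V-2\Im(\bar\phi\,h\phi)$ are bounded in $L^2$. From \eqref{wick2},
\begin{equation}\label{Rt}
\frac N2\int\eta^2dx=\mathcal R_t+\frac{N+1}{2N}\sigma^2+\sigma\int V\,dx+\int\Big(\frac{r^2}2+r|\phi|^2\Big)dx,
\end{equation}
where $\mathcal R_t=\frac N2\int\zeta\diamond\zeta+\int r\zeta$. The last term in \eqref{Rt} is bounded. The two terms before it do not depend on $t$, since $\int V\,dx$ is conserved.

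For $X_t$ we use \eqref{wick1}, with $\theta=\E_{f_t}[\overline{Az}\,z]$. Since $\E_{f_t}[\bar bu]=\theta-\overline{h\phi}\,\phi$, identity \eqref{mean} gives $2\Im\theta=\dt r$. The term $2\sigma\Im\zeta'$ produced by the contraction cancels the one produced by $\eta-\zeta=-\sigma/N$. Also $\sigma\int\dt V\,dx=0$. What remains is
\[
X_t=2N\Im\int\zeta\diamond\zeta'\,dx+\int\Big(2r\Im\zeta'+r\,\dt V+\dt r\,\big(\zeta+|\phi|^2\big)\Big)dx .
\]
Lemmas \ref{L:chaos} and \ref{L:nelson} now give, for all $p\ge2$,
\begin{equation}\label{XR}
\|X_t\|_{L^p(f_t^{\otimes N})}\le Cp\Big(1+\frac pN\Big),\qquad \E_{f_t^{\otimes N}}e^{-2\mathcal R_t}\le C .
\end{equation}

The term $p^2/N$ in \eqref{XR} prevents a direct use of \eqref{DV}. We deal with it through the following rough bound on $\ell_t=\log(dF_t/df_t^{\otimes N})$.

\begin{lemma}\label{L:rough}
With $p=N+2$, we have $\|(\ell_t)_+\|_{L^p(F_t)}\le CN$ for $t\le T$.
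\end{lemma}

\begin{proof}
Let $\lambda_t=\log(df_t/d\mu)$ and $\Sigma_t=\sum_j\lambda_t(u_j)$. By Lemma \ref{L:reg} and \eqref{gd}, the quadratic polynomial $\lambda_t$ is bounded in $L^2(\mu)$ and in $L^2(f_t)$. By (G1), there is $a\in(0,1]$ such that
\begin{equation}\label{Sig}
\E_{\muN}e^{a|\Sigma_t|}+\E_{f_t^{\otimes N}}e^{a|\Sigma_t|}\le e^{CN}.
\end{equation}
In particular, $\|\Sigma_0\|_{L^{2p}(F_0)}\le CN$. Lemma \ref{L:transfer}\,(ii), with $\nu=\muN$, and \eqref{gibbs} then give $\|R_\Lambda\|_{L^p(F_0)}\le CN$.

Write $\ell_t=\ell'+\ell''$, where $\ell'=\log(dF_t/d\rho)$ and $\ell''=\log(d\rho/df_t^{\otimes N})$. Since the flow is invertible and preserves $\rho$,
\[
\|\ell'\|_{L^p(F_t)}=\Big\|\log\frac{dF_0}{d\rho}\Big\|_{L^p(F_0)}=\|\Sigma_0+R_\Lambda+\log Z_{N,\Lambda}\|_{L^p(F_0)}\le CN .
\]
By the Cauchy-Schwarz inequality, \eqref{gibbs} and \eqref{Sig},
\[
\E_\rho e^{a\ell''/2}=\E_{\muN}\Big[\Big(\frac{d\rho}{d\muN}\Big)^{1+a/2}e^{-a\Sigma_t/2}\Big]\le e^{CN}.
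\]
Lemma \ref{L:transfer}\,(i), with $\nu=\rho$ and $F=F_t$, gives $\|\ell''_+\|_{L^p(F_t)}\le CN$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:entL}]
Let $\mathcal E(t)=\E_{F_t}\ell_t$, which is at most $CN$ by Lemma \ref{L:rough}. The flow of \eqref{sysL} preserves Lebesgue measure on $E^N$, and $\det\gamma$ is constant. Hence $\ell_t(\uu(t))$ is the increment of $\sum_j\langle z_j,\gamma^{-1}z_j\rangle$ between times $0$ and $t$. By Lemma \ref{L:id}, \eqref{Rt} and $\E_{F_0}\mathcal R_0=0$,
\[
\mathcal E(t)\le C-\E_{F_t}\mathcal R_t+\int_0^t\E_{F_{t'}}|X_{t'}|\,dt' .
\]
By \eqref{DV} and \eqref{XR}, we have $-\E_{F_t}\mathcal R_t\le\frac12\mathcal E(t)+C$. By Lemma \ref{L:transfer}\,(ii) with exponent $1$, and \eqref{XR},
\[
\E_{F_t}|X_t|\le C\big(1+\E_{F_t}(\ell_t)_++N^{-1}\E_{F_t}(\ell_t)_+^2\big).
\]
Let $C_2$ be twice the constant in Lemma \ref{L:rough}. Splitting according to whether $\ell_t>C_2N$, we get
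\[
\E_{F_t}(\ell_t)_+^2\le C_2N\,\E_{F_t}(\ell_t)_++(C_2N)^{-N}\E_{F_t}(\ell_t)_+^{N+2}\le C_2N\big(\mathcal E(t)+1\big)+(C_2N)^22^{-N}.
\]
Therefore $\E_{F_t}|X_t|\le C(1+\mathcal E(t))$. Altogether, $\mathcal E(t)\le C+C\int_0^t\mathcal E(t')\,dt'$, and Gronwall's inequality completes the proof.
\end{proof}

\subsection{Proof of the convergence}

We return to measures on the full space.

\begin{proof}[Proof of Theorem \ref{T:ent}]
Fix $N$, and let $\Lambda\to\infty$ along a sequence with $\PP_{N,\Lambda}\to\PP_N$. By \eqref{gd} and Pinsker's inequality, $f^\Lambda\to f$ in total variation. The fourth moments in $H^{-1}$ are bounded, so $\mathcal W(f^\Lambda,f)\to0$. The observation at the end of Section 3 then gives $f_t^\Lambda\to f_t$ weakly.

The solution to \eqref{sysL} with initial law $F_0^\Lambda$ has path law $\frac{dF_0^\Lambda}{d\rho_{N,\Lambda}}(\uu(0))\,\PP_{N,\Lambda}$. Let $\chi$ be a bounded continuous function on $(H^{-1})^N$. The total variation distance from this path law to $\chi(\uu(0))\PP_{N,\Lambda}$ is
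\[
\|F_0^\Lambda-\chi\rho_{N,\Lambda}\|_{\mathrm{TV}}\longrightarrow\|f^{\otimes N}-\chi\rho_N\|_{\mathrm{TV}} .
\]
The limit can be made arbitrarily small by the choice of $\chi$. Moreover, $\chi(\uu(0))\PP_{N,\Lambda}$ converges weakly to $\chi(\uu(0))\PP_N$. Hence the path laws converge weakly to $\PP_N^{f^{\otimes N}}$, and $F_t^\Lambda\to F_t^N$. Proposition \ref{P:entL} and lower semicontinuity now give \eqref{ent}.

The measure $F_t^N$ is exchangeable, as a limit of exchangeable measures. By superadditivity of entropy relative to a product measure, its $k$-marginal has entropy at most $C/\lfloor N/k\rfloor$ relative to $f_t^{\otimes k}$. Pinsker's inequality gives the first bound in \eqref{tv}. For the second, apply \eqref{DV} to
\[
Y=cN\Big|\frac1N\sum_j\psi(u_j)-\int\psi\,df_t\Big|^2 ,
\]
which satisfies $\E_{f_t^{\otimes N}}e^Y\le2$ for small $c$, by Hoeffding's inequality.
\end{proof}

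\end{document}
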